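\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage[round]{natbib}
\usepackage[hidelinks]{hyperref}

\newtheorem{problem}{Problem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{algo}{Algorithm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\poly}{\operatorname{poly}}
\newenvironment{pf}[1][Proof]{\par\noindent\textbf{#1:}\ }{\ $\blacksquare$\par\medskip}

\setlist{itemsep=2pt,topsep=3pt}

\title{\Large\textbf{Sublinear-Time Evaluation of Multilinear Polynomials after Almost Linear Preprocessing}}
\author{Claude}
\date{Autonomous unpublished manuscript}

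\begin{document}
\maketitle

\begin{abstract}
\noindent
I consider a multilinear polynomial with $m$ variables and $n=2^m$ coefficients that is to be evaluated at many points.
The Kedlaya--Umans algorithm and its successors solve this task when the degree in each variable is large, but they leave the multilinear case open.
I first show that a constant number of fixed orthonormal bases suffices to represent every rank-one tensor sparsely and with very high accuracy.
From this I derive a deterministic data structure that is built in time $n\poly(\log n)$ and returns exact values in time $O(n^{0.722})$, over the integers or any finite field and up to polynomial factors in the bit length.
More precisely, the exponent can be any number above $1/(2\ln 2)$, and I prove that this threshold is optimal among well-conditioned linear data structures of almost linear size.
Both statements extend to tensors of any fixed side length.
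With a larger table, the method evaluates the polynomial at $n$ arbitrary points in time $O(n^{1.49})$, which the standard reduction to matrix multiplication could not achieve even if $\omega=2$.
\end{abstract}

\newpage

\section{Introduction}
\label{sec_intro}

Evaluating a dense polynomial once requires reading all of its coefficients, but evaluating it repeatedly need not require reading them each time.
For polynomials of large degree in each variable, this saving is well understood \citep{BM1974,KU2011,BGGKU2022}.
Much less is known for multilinear polynomials, although they are among the most common ones: they describe the multilinear extension of a table, the expectation of a function of independent bits, and the payoff of a mixed strategy profile in a game with two actions per player.

I study this case within a slightly larger class.
Fix an integer $d\geq2$, write $[d]=\{0,\dots,d-1\}$, and consider the multilinear form
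\begin{equation}\label{eq_form}
    f(x)=\sum_{a\in[d]^m} f_a\, x_{1,a_1}x_{2,a_2}\cdots x_{m,a_m} \; ,
\end{equation}
which has $n=d^m$ coefficients and takes $m$ vectors $x_1,\dots,x_m$ of length $d$ as arguments.
Setting $x_i=(1,z_i,\dots,z_i^{d-1})$ gives an arbitrary polynomial of degree below $d$ in each variable $z_i$, so $d=2$ corresponds to multilinear polynomials.
The coefficients and arguments are integers of at most $b$ bits, or elements of a finite field with at most $2^b$ elements.
Direct evaluation takes time $n\poly(m,b)$.\footnote{
    Time refers to bit operations on a deterministic random access machine.
    Implied constants may depend on $d$, on the slack $\epsilon$ in the exponent and, in Section~\ref{subsec_many}, on the density $\varphi$.
}
The literature leaves two questions unanswered.

\begin{problem}[Evaluation with Preprocessing]\label{prob_single}
Can $f$ be preprocessed in time $n^{1+o(1)}\poly(b)$ so that any value $f(x)$ can afterwards be computed in time $n^{1-c}\poly(b)$, for a constant $c>0$?
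\end{problem}

\begin{problem}[Multipoint Evaluation]\label{prob_many}
How fast can a multilinear polynomial be evaluated at $n$ arbitrary points?
In particular, is there an algorithm with exponent below $3/2$, the limit of the approach via matrix multiplication?
\end{problem}

I answer Problem~\ref{prob_single} affirmatively for every $d$.
Define
\begin{equation}\label{eq_alpha}
    h_d=\frac12+\frac13+\dots+\frac1d \quad\text{and}\quad \alpha_d=\frac{h_d}{\ln d}<1 \; ,
\end{equation}
so that $\alpha_2=0.7213\ldots$ and $\alpha_3=0.7585\ldots$\,.
For any $\epsilon>0$, preprocessing time $n\poly(m,b)$ suffices for query time $n^{\alpha_d+\epsilon}\poly(b)$ (Proposition~\ref{prop_main}).
For multilinear polynomials, the cost of a query thus falls from $2^m$ to essentially $(\sqrt e)^m$.
I also show that $\alpha_d$ is the exact threshold for linear data structures that have almost linear size and do not amplify noise in the stored values (Proposition~\ref{prop_lower}).

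Regarding Problem~\ref{prob_many}, I obtain a trade-off between preprocessing and query time (Proposition~\ref{prop_tradeoff}), which yields the exponent $1.49$ (Proposition~\ref{prop_multipoint}).
This answers the second part of the problem.
I do not determine the best possible exponent, and the existence of an almost linear algorithm remains open.

All upper bounds rest on one observation (Lemma~\ref{lemma_split}).
Expand the rank-one tensor $x_1\otimes\dots\otimes x_m$ in a product basis and keep only its large coefficients.
The discarded part is exponentially small, though not nearly small enough to be ignored.
However, a filter over roots of unity writes it as a sum of only $O(m^2)$ rank-one tensors.
Each of them is a new query and can be expanded in whichever stored basis suits it best.
Accuracy therefore improves from round to round, while the exponent of the cost stays put.

\paragraph*{Contribution}

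Univariate multipoint evaluation in almost linear time goes back to \citet{BM1974}, and the data structure version of the problem is studied by \citet{Miltersen1995}.
\citet{KU2011} evaluate a multivariate polynomial over a finite field at $N$ points in time almost linear in $d^m+N$, provided $m\leq d^{o(1)}$.
They also obtain a univariate data structure of almost linear size with very fast queries.
\citet{BGKM2022} lift the restriction on $m$ in small characteristic, \citet{BGGKU2022} do so for all finite fields, and \citet{GHHKS2023} treat rational and approximate complex evaluation.
In all of these multivariate results the running time is almost linear only as $d\to\infty$.
The algorithms lose at least a constant factor per variable, which for fixed $d$ amounts to a power of $n$.
The tables of \citet{BKW2019}, based on Kakeya sets, are likewise much larger than $n$ for multilinear polynomials over large fields.
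To my knowledge, Problem~\ref{prob_single} has so far been solved only when the arguments range over a set of bounded size.\footnote{
    If $d=2$ and the $z_i$ take $q$ possible values, one can store the polynomial on every grid $\{z,z'\}^m$.
    The two most frequent values in a query account for at least $2m/q$ coordinates, and interpolating in the others takes about $n^{1-2/q}$ steps.
    This saving disappears as $q$ grows.
}
My exponent does not depend on the field, and the table exceeds the input only by a factor $\poly(m,b)$.
From \citet{KU2011} I borrow the repeated use of Chinese remaindering to make the inputs small.

For multipoint evaluation with fixed $d$, the standard method is that of \citet{NZ2004}, which builds on \citet{BK1978}.
It splits the variables into two halves and, for $n$ points, multiplies a $\sqrt n\times\sqrt n$ matrix by a $\sqrt n\times n$ matrix.
With $\omega$ the exponent of matrix multiplication, this takes $n^{(\omega+1)/2+o(1)}$ operations, or $n^{13/8+o(1)}$ under the recent bound $\omega\leq9/4$ \citep{OpenAI2026,Li2026}.
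Rectangular matrix multiplication can lower this exponent, but not below $3/2$, since the second matrix has $n^{3/2}$ entries.
Proposition~\ref{prop_multipoint} passes this limit and uses no fast matrix multiplication.

Several ingredients come from information theory.
That a product vector is close to the span of its likely coordinates is the typical subspace argument of \citet{Schumacher1995}.
The constant $h_d$ is the known mean entropy of a unit vector in a random basis \citep{Wootters1990,JRW1994}.
The idea of spending side information on a better choice of basis appears in \citet{DB2001} and \citet{HJW2002}.
These works aim at a vanishing error, whereas exact evaluation calls for an error smaller than any fixed power of $n$.
Iterating on a residual is familiar from matching pursuit \citep{MZ1993} and from \citet{LV2010}.
What I add is that the residual can be returned to the class of rank-one tensors at a cost polynomial in $m$.
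The lower bound uses a moment inequality of the kind studied by \citet{Lieb1978} for coherent states, together with the usual tensorization argument \citep{Beckner1975}.

\paragraph*{Outline}

Section~\ref{sec_rep} develops the sparse representation, Section~\ref{sec_eval} turns it into algorithms, and Section~\ref{sec_opt} establishes the lower bound.
Proofs omitted there are in Appendices~\ref{app_rep}, \ref{app_eval} and \ref{app_opt}.
Section~\ref{sec_conclusion} discusses what remains open.

\section{Representation}
\label{sec_rep}

Equip $V=(\C^d)^{\otimes m}$ with the standard inner product and norm.
A \emph{product vector} is an element $x=x_1\otimes\dots\otimes x_m$.
The form \eqref{eq_form} extends to a linear functional on $V$ with $|f(v)|\leq\|f\|\,\|v\|$, where $\|f\|$ is the Euclidean norm of the coefficients.
Hence, if $x$ is close to a combination of few vectors at which $f$ has been tabulated, then $f(x)$ is close to the same combination of table entries.

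A \emph{product basis} is a tuple $U=(U_1,\dots,U_m)$ of unitary $d\times d$ matrices.
If $u_{i,j}$, $j\in[d]$, are the columns of $U_i$, then the vectors $u_a=u_{1,a_1}\otimes\dots\otimes u_{m,a_m}$, $a\in[d]^m$, form an orthonormal basis of $V$.
For a non-zero product vector $x$, write
$$
    x_i=\sum_{j\in[d]}c_{i,j}u_{i,j} \; , \qquad
    c_a=\prod_{i=1}^m c_{i,a_i} \; , \qquad
    p_{i,j}=\frac{|c_{i,j}|^2}{\|x_i\|^2} \; .
$$
Then $x=\sum_a c_au_a$, and each $p_i=(p_{i,j})_{j}$ is a probability vector.
With $h(p)=\sum_j p_j\ln(1/p_j)$, define the entropies $h(U_i,x_i)=h(p_i)$ and $H(U,x)=\sum_{i=1}^m h(U_i,x_i)$.

Fix $\tau>0$ and $0<\delta\leq1$, let $\kappa$ be an integer with $\tau+4\delta\leq\kappa\delta\leq\tau+5\delta$, and set
$$
    \eta=\frac{\delta}{2d} \; , \qquad \theta=e^{\eta\delta/2}>1 \; , \qquad T=\kappa m \; .
$$
Let $J=O(m^2)$ be the smallest power of two exceeding $m(T+1)$, and let $\zeta=e^{2\pi\ii/J}$.
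Given $U$ and $x$, I call integers $k_{i,j}$ \emph{scores} if
\begin{equation}\label{eq_scores}
    \min\Big\{\frac{\ln(1/p_{i,j})}{\delta},\,T+1\Big\}
    \;\leq\; k_{i,j}\;\leq\;
    \min\Big\{\frac{\ln(1/p_{i,j})}{\delta}+2,\,T+1\Big\} \; ,
\end{equation}
where $\ln(1/0)=\infty$.
Scores always exist, and they lie in $\{0,\dots,T+1\}$.
Finally, let $k(a)=\sum_i k_{i,a_i}$ and
$$
    A=\{a\in[d]^m: k(a)\leq T\} \; , \qquad
    x(z)=\bigotimes_{i=1}^m\Big(\sum_{j\in[d]}z^{k_{i,j}}c_{i,j}u_{i,j}\Big) \; .
$$

\begin{lemma}\label{lemma_split}
Suppose $H(U,x)\leq\tau m$.
For $l=0,\dots,J-1$, define the product vectors
$$
    x^{(l)}=g_l\,x(\theta\zeta^l) \; , \quad\text{where}\quad
    g_l=\frac1J\sum_{k=T+1}^{J-1}(\theta\zeta^l)^{-k} \; .
$$
Then
\begin{itemize}
    \item[(i)] $|A|\leq e^{(\tau+5\delta)m}$;
    \item[(ii)] $x=\sum_{a\in A}c_au_a+\sum_{l=0}^{J-1}x^{(l)}$;
    \item[(iii)] $\sum_{l=0}^{J-1}\|x^{(l)}\|\leq\lambda\|x\|$, where $\lambda=\theta^{-m}/(\theta-1)$.
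\end{itemize}
\end{lemma}

\begin{pf}
If $a\in A$, then every $k_{i,a_i}$ is at most $T$, so the left inequality in \eqref{eq_scores} gives $\ln(1/p_{i,a_i})\leq\delta k_{i,a_i}$.
Hence $\prod_i p_{i,a_i}\geq e^{-\delta T}$.
These products sum to one over $[d]^m$, so $|A|\leq e^{\delta T}\leq e^{(\tau+5\delta)m}$.
This proves (i).

Write $x(z)=\sum_k z^ky_k$ with $y_k=\sum_{a:\,k(a)=k}c_au_a$.
This polynomial has degree at most $m(T+1)<J$, so averaging over the $J$th roots of unity isolates its coefficients:
$$
    y_k=\frac1J\sum_{l=0}^{J-1}(\theta\zeta^l)^{-k}\,x(\theta\zeta^l) \quad\text{for}\quad 0\leq k<J \; .
$$
Summing over $k>T$ gives $\sum_{a\notin A}c_au_a=\sum_l x^{(l)}$, which is (ii).

For (iii), let $0<p\leq1$ and $y=\ln(1/p)$.
Taylor's theorem gives $e^{\eta y}\leq1+\eta y+\frac12\eta^2y^2e^{\eta y}$.
Since $\eta\leq1/2$ and $y^2e^{-y/2}\leq16/e^2<4$, multiplying by $p=e^{-y}$ yields
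$$
    p^{1-\eta}\leq p+\eta\, p\ln(1/p)+2\eta^2 \; .
$$
The right inequality in \eqref{eq_scores} gives $\theta^{2k_{i,j}}=e^{\eta\delta k_{i,j}}\leq e^{2\eta\delta}p_{i,j}^{-\eta}$ whenever $p_{i,j}>0$.
Using $2d\eta=\delta$, we get
$$
    \sum_{j}p_{i,j}\theta^{2k_{i,j}}
    \leq e^{2\eta\delta}\big(1+\eta h(p_i)+2d\eta^2\big)
    \leq e^{\eta(h(p_i)+3\delta)} \; .
$$
The columns of each $U_i$ are orthonormal, so taking the product over $i$ shows that
$\|x(z)\|^2\leq e^{\eta(\tau+3\delta)m}\|x\|^2$ whenever $|z|=\theta$.
On the other hand, $\theta^{2T}=e^{\eta\delta\kappa m}\geq e^{\eta(\tau+4\delta)m}$.
Therefore,
$$
    \theta^{-T}\|x(\theta\zeta^l)\|\leq e^{-\eta\delta m/2}\|x\|=\theta^{-m}\|x\| \quad\text{for every } l \; .
$$
Statement (iii) follows because $\sum_l|g_l|\leq\sum_{k>T}\theta^{-k}=\theta^{-T}/(\theta-1)$.
\end{pf}

The vectors $x^{(l)}$ may have high entropy in the basis $U$.
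To iterate, we need a family of bases that contains a suitable one for every product vector.
I call a finite family $\calB$ of product bases a \emph{$\tau$-cover} if for each non-zero product vector $x$ there is a $U\in\calB$ with $H(U,x)\leq\tau m$.
The basis vectors of $U$ are then denoted by $u^U_a$.

\begin{proposition}[Sparse Representation]\label{prop_rep}
Let $\calB$ be a $\tau$-cover, and let $m$ be large enough that $\lambda\leq\min\{1/2,\theta^{-m/2}\}$.
For every product vector $x$ and every integer $L\geq1$, there is a coefficient vector $\gamma=(\gamma_{U,a})$ with at most $J^Le^{(\tau+5\delta)m}$ non-zero entries such that
$$
    \Big\|x-\sum_{U\in\calB}\sum_{a\in[d]^m}\gamma_{U,a}u_a^U\Big\|\leq\theta^{-mL/2}\|x\|
    \quad\text{and}\quad \|\gamma\|\leq2\|x\| \; .
$$
\end{proposition}

\begin{pf}
Start with the list consisting of $x$, and with $\gamma=0$.
In each of $L$ rounds, apply Lemma~\ref{lemma_split} to every non-zero vector $y$ in the list, using a basis $U\in\calB$ with $H(U,y)\leq\tau m$.
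Add the coefficient $c_a$ to $\gamma_{U,a}$ for each $a\in A$, and replace $y$ by $y^{(0)},\dots,y^{(J-1)}$.
By statement (ii), $x$ always equals $\sum\gamma_{U,a}u_a^U$ plus the sum of the list.
By statement (iii), the norms in the list add up to at most $\lambda^t\|x\|$ after $t$ rounds, which gives the error bound.
The lemma is applied at most $1+J+\dots+J^{L-1}\leq J^L$ times, so statement (i) gives the number of non-zero entries.
The update due to $y$ has Euclidean norm at most $\|y\|$, and hence $\|\gamma\|\leq\sum_{t\geq0}\lambda^t\|x\|\leq2\|x\|$.
\end{pf}

\paragraph*{Construction of Covers}

If $W$ is a Haar-distributed unitary matrix and $v\in\C^d$ is a unit vector, the squared moduli of the coordinates of $v$ in the basis $W$ form a vector $p$ that is uniformly distributed on the probability simplex.
Each $p_j$ has the Beta$(1,d-1)$ distribution, so for real $k>0$,
\begin{equation}\label{eq_moments}
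    \mu(k):=\E\,p_j^k=\prod_{t=1}^{d-1}\frac{t}{k+t}
    \quad\text{and}\quad
    \E\,h(p)=-d\,\mu'(1)=h_d \; .
\end{equation}
More generally, let $\varphi\geq0$ be a bounded measurable function on the simplex with $\E\,\varphi(p)=1$.
I call such a $\varphi$ a \emph{density} and define
$$
    R_\varphi=\E\big[\varphi(p)\ln\varphi(p)\big]\geq0
    \quad\text{and}\quad
    \tau_\varphi=\E\big[\varphi(p)h(p)\big] \; .
$$

For algorithmic use, a sequence of $\tau$-covers, one for each large $m$, is called \emph{effective} if it has three properties.
First, all matrices $U_i$ come from a finite set $\calU$ of unitary matrices over $\Q(\ii)$ that does not depend on $m$.
Second, the members of $\calB$ can be listed in time $|\calB|\poly(m)$.
Third, a member with $H(U,x)\leq\tau m$ can be found in time $\poly(m)$ once the numbers $h(W,x_i)$, $W\in\calU$, are known to some constant accuracy.

\begin{lemma}\label{lemma_covers}
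Let $\epsilon>0$.
\begin{itemize}
    \item[(i)] There are effective $(h_d+\epsilon)$-covers whose size does not depend on $m$.
    \item[(ii)] For every density $\varphi$, there are effective $(\tau_\varphi+\epsilon)$-covers of size at most $e^{(R_\varphi+\epsilon)m}$.
\end{itemize}
\end{lemma}

For $d=2$, three bases already come close to the bound in (i).
Take $U=(W,\dots,W)$, with $W$ an eigenbasis of one of the three Pauli matrices.
The probability vectors of $v\in\C^2$ in these eigenbases have entries $(1\pm\sqrt{y_t})/2$, where $y_1+y_2+y_3=1$.
Their entropies equal $\ln2-\sum_{j\geq1}y_t^j/(2j(2j-1))$, a concave function of $y_t$.
The average entropy is therefore at most the value at $y_t=1/3$, which is below $0.745\ln2$ \citep[cf.][]{Sanchez1993}.

\section{Evaluation}
\label{sec_eval}

Proposition~\ref{prop_rep} is approximate, and necessarily so.\footnote{
    The product vectors form an irreducible variety that spans $V$.
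    They can therefore not be contained in finitely many proper subspaces, and no finite table represents all of them exactly with fewer than $n$ terms.
}
For integer inputs, however, an error of at most $1/4$ can be removed by rounding.
This leads to the following procedure.

\begin{algo}[Evaluation for Small Integers]\label{algo_eval}
Fix an effective $\tau$-cover $\calB$ and a number of rounds $L$.

\noindent Given $f$, store $F_U(a)=f(u_a^U)$ for all $U\in\calB$ and $a\in[d]^m$.

\noindent Given $x$, start with the list consisting of $x$ and with $\sigma=0$.
In each of $L$ rounds, do the following for every non-zero $y$ in the current list:
\begin{enumerate}
    \item find $U\in\calB$ with $H(U,y)\leq\tau m$, and compute the coordinates $c_{i,j}$ and scores $k_{i,j}$ of $y$;
    \item enumerate the set $A$ and add $\sum_{a\in A}c_aF_U(a)$ to $\sigma$;
    \item place the vectors $y^{(0)},\dots,y^{(J-1)}$ of Lemma~\ref{lemma_split} in the list for the next round.
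\end{enumerate}
Return the integer closest to $\sigma$.
\end{algo}

If the inputs have $O(\log m)$ bits, then $L=O(\log m)$ rounds suffice, and the overhead $J^L=m^{O(\log m)}$ is subexponential.
Two rounds of Chinese remaindering reduce the general case to this one.
Appendix~\ref{app_eval} supplies the details, which give the next lemma.

\begin{lemma}\label{lemma_structure}
Let $\calB$ be an effective $\tau$-cover and $\epsilon>0$.
Over the integers or any finite field, $f$ can be preprocessed in time $|\calB|\,n\poly(m,b)$ so that each value $f(x)$ can be computed exactly in time $e^{(\tau+\epsilon)m}\poly(b)$.
\end{lemma}

\subsection{Almost Linear Preprocessing: Single Queries}
\label{subsec_single}

\begin{proposition}[Evaluation with Preprocessing]\label{prop_main}
Fix $d\geq2$ and $\epsilon>0$.
Let $f$ be as in \eqref{eq_form}, with coefficients and arguments that are integers of at most $b$ bits or elements of a finite field of size at most $2^b$.
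There is a deterministic data structure that is built from $f$ in time $n\poly(m,b)$ and computes $f(x)$ exactly, for any $x$, in time $n^{\alpha_d+\epsilon}\poly(b)$.
\end{proposition}

\begin{pf}
Combine Lemma~\ref{lemma_covers}(i) and Lemma~\ref{lemma_structure}, both with $(\epsilon\ln d)/2$ in place of $\epsilon$, and note that $e^{h_dm}=n^{\alpha_d}$.
\end{pf}

The bound holds in the worst case, and queries may depend on earlier answers.

\subsection{Larger Tables: Multipoint Evaluation}
\label{subsec_many}

When many queries are expected, it pays to store more bases.
Combining Lemma~\ref{lemma_covers}(ii) with Lemma~\ref{lemma_structure} gives the following.

\begin{proposition}[Trade-Off]\label{prop_tradeoff}
In the setting of Proposition~\ref{prop_main}, fix a density $\varphi$.
There is a deterministic data structure with preprocessing time $n\,e^{(R_\varphi+\epsilon)m}\poly(b)$ and query time $e^{(\tau_\varphi+\epsilon)m}\poly(b)$.
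\end{proposition}

For $n$ queries, the two costs balance when $R_\varphi=\tau_\varphi$.
For $d=2$, Appendix~\ref{app_eval} exhibits a step function $\varphi$ for which both numbers are below $0.338<0.49\ln2$.

\begin{proposition}[Multipoint Evaluation]\label{prop_multipoint}
A multilinear polynomial with $n=2^m$ coefficients, over the integers or any finite field, can be evaluated at $N$ arbitrary points in deterministic time $(n^{1.49}+Nn^{0.49})\poly(b)$.
The points may be revealed one at a time.
\end{proposition}

\section{Optimality}
\label{sec_opt}

The exponent $\alpha_d$ arises as the entropy in a random product basis, and one might hope to lower it by tabulating $f$ at other vectors.
I now show that this is impossible as long as the answers are well-conditioned linear combinations of the table entries.

A \emph{linear scheme} of size $S$ with $Q$ probes and condition number $C$ consists of unit vectors $w_1,\dots,w_S\in V$ with the following property.
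For every unit product vector $x$ there is a $\gamma\in\C^S$ with at most $Q$ non-zero entries such that
\begin{equation}\label{eq_scheme}
    \Big\|x-\sum_{s=1}^S\gamma_sw_s\Big\|\leq\frac12 \quad\text{and}\quad \|\gamma\|\leq C \; .
\end{equation}
The $w_s$ need not be product vectors.
The first condition says that $\sum_s\gamma_sf(w_s)$ is within $\|f\|/2$ of $f(x)$ for all $f$.
The second says that independent errors of equal variance in the table entries have their standard deviation amplified by at most $C$.

\begin{lemma}\label{lemma_moments}
Let $x_1,\dots,x_m$ be independent and uniformly distributed unit vectors in $\C^d$.
Then $\E\,|\langle w,x_1\otimes\dots\otimes x_m\rangle|^{2k}\leq\mu(k)^m\|w\|^{2k}$ for all $w\in V$ and all real $k\geq1$.
\end{lemma}

\begin{proposition}[Optimal Exponent of Linear Schemes]\label{prop_lower}
Fix $d\geq2$.
\begin{itemize}
    \item[(i)] Every linear scheme satisfies $S\,Q^{k-1}(2C)^{2k}\geq\mu(k)^{-m}$ for all real $k\geq1$.
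    \item[(ii)] If $S\leq n^{1+o(1)}$ and $C\leq n^{o(1)}$, then $Q\geq n^{\alpha_d-o(1)}$.
    \item[(iii)] Conversely, for every $\epsilon>0$ and all large $m$, there is a linear scheme with $S=O(n)$, $C=2$ and $Q\leq n^{\alpha_d+\epsilon}$. It satisfies \eqref{eq_scheme} even with $\exp(-m^{3/2})$ in place of $1/2$.
\end{itemize}
\end{proposition}

For $d=2$, the right-hand side in (i) equals $(k+1)^m$.
Suppose $C\leq n^{o(1)}$.
Since $k$ is arbitrary, $Q=n^{o(1)}$ forces $S$ to grow faster than any power of $n$.
The very fast queries of \citet{KU2011} thus have no multilinear counterpart in this model.
Moreover, $k=3$ gives $S\,(nQ)^2\geq n^{4-o(1)}$, so building such a table and probing it for $n$ queries costs at least $n^{4/3-o(1)}$.

These lower bounds apply only to the model just defined.
They do not restrict ill-conditioned schemes, nor algorithms that exploit integer or finite field arithmetic in other ways.
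Over finite fields, strong lower bounds for unrestricted linear data structures are known to imply new constructions of rigid matrices \citep{DGW2019}.

\section{Conclusion}
\label{sec_conclusion}

I have shown that almost linear preprocessing buys a polynomial saving in the evaluation of any multilinear form, identified the best such saving for well-conditioned linear schemes, and brought multilinear multipoint evaluation below the exponent $3/2$.
The algorithms follow from the fact that the error of truncating a product vector is itself a short sum of product vectors.

Two gaps remain.
For tables of superlinear size, Propositions~\ref{prop_tradeoff} and~\ref{prop_lower} do not meet: for $n$ queries, they place the exponent of well-conditioned table lookup between $4/3$ and $1.49$.
And an algorithm that sees all points in advance need not work by table lookup at all, so almost linear multipoint evaluation is not ruled out.

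\begin{thebibliography}{99}
\small

\bibitem[Beckner(1975)]{Beckner1975}
Beckner, W. (1975). Inequalities in Fourier analysis. \emph{Annals of Mathematics} 102.

\bibitem[Bhargava et~al.(2022a)]{BGKM2022}
Bhargava, V., S. Ghosh, M. Kumar and C.~K. Mohapatra (2022a). Fast, algebraic multivariate multipoint evaluation in small characteristic and applications. \emph{Proceedings of STOC}; arXiv:2111.07572.

\bibitem[Bhargava et~al.(2022b)]{BGGKU2022}
Bhargava, V., S. Ghosh, Z. Guo, M. Kumar and C. Umans (2022b). Fast multivariate multipoint evaluation over all finite fields. \emph{Proceedings of FOCS}.

\bibitem[Bj\"orklund et~al.(2019)]{BKW2019}
Bj\"orklund, A., P. Kaski and R. Williams (2019). Generalized Kakeya sets for polynomial evaluation and faster computation of fermionants. \emph{Algorithmica} 81.

\bibitem[Borodin and Moenck(1974)]{BM1974}
Borodin, A. and R. Moenck (1974). Fast modular transforms. \emph{Journal of Computer and System Sciences} 8.

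\bibitem[Brent and Kung(1978)]{BK1978}
Brent, R.~P. and H.~T. Kung (1978). Fast algorithms for manipulating formal power series. \emph{Journal of the ACM} 25.

\bibitem[Devetak and Berger(2001)]{DB2001}
Devetak, I. and T. Berger (2001). Low-entanglement remote state preparation. \emph{Physical Review Letters} 87.

\bibitem[Dvir et~al.(2019)]{DGW2019}
Dvir, Z., A. Golovnev and O. Weinstein (2019). Static data structure lower bounds imply rigidity. \emph{Proceedings of STOC}.

\bibitem[Ghosh et~al.(2023)]{GHHKS2023}
Ghosh, S., P. Harsha, S. Herdade, M. Kumar and R. Saptharishi (2023). Fast numerical multivariate multipoint evaluation. \emph{Proceedings of FOCS}.

\bibitem[Hayden et~al.(2002)]{HJW2002}
Hayden, P., R. Jozsa and A. Winter (2002). Trading quantum for classical resources in quantum data compression. \emph{Journal of Mathematical Physics} 43.

\bibitem[Jozsa et~al.(1994)]{JRW1994}
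Jozsa, R., D. Robb and W.~K. Wootters (1994). Lower bound for accessible information in quantum mechanics. \emph{Physical Review A} 49.

\bibitem[Kedlaya and Umans(2011)]{KU2011}
Kedlaya, K.~S. and C. Umans (2011). Fast polynomial factorization and modular composition. \emph{SIAM Journal on Computing} 40.

\bibitem[Li(2026)]{Li2026}
Li, B. (2026). Semidirect sums of tensors and the matrix multiplication exponent. arXiv:2611.04175.

\bibitem[Lieb(1978)]{Lieb1978}
Lieb, E.~H. (1978). Proof of an entropy conjecture of Wehrl. \emph{Communications in Mathematical Physics} 62.

\bibitem[Lyubarskii and Vershynin(2010)]{LV2010}
Lyubarskii, Y. and R. Vershynin (2010). Uncertainty principles and vector quantization. \emph{IEEE Transactions on Information Theory} 56.

\bibitem[Mallat and Zhang(1993)]{MZ1993}
Mallat, S. and Z. Zhang (1993). Matching pursuits with time-frequency dictionaries. \emph{IEEE Transactions on Signal Processing} 41.

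\bibitem[Miltersen(1995)]{Miltersen1995}
Miltersen, P.~B. (1995). On the cell probe complexity of polynomial evaluation. \emph{Theoretical Computer Science} 143.

\bibitem[N\"usken and Ziegler(2004)]{NZ2004}
N\"usken, M. and M. Ziegler (2004). Fast multipoint evaluation of bivariate polynomials. \emph{Proceedings of ESA}.

\bibitem[OpenAI(2026)]{OpenAI2026}
OpenAI (2026). An upper bound of 9/4 for the matrix multiplication exponent. Preprint, \texttt{github.com/openai/math}.

\bibitem[S\'anchez(1993)]{Sanchez1993}
S\'anchez, J. (1993). Entropic uncertainty and certainty relations for complementary observables. \emph{Physics Letters A} 173.

\bibitem[Schumacher(1995)]{Schumacher1995}
Schumacher, B. (1995). Quantum coding. \emph{Physical Review A} 51.

\bibitem[Wootters(1990)]{Wootters1990}
Wootters, W.~K. (1990). Random quantum states. \emph{Foundations of Physics} 20.

\bibitem[Yates(1937)]{Yates1937}
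Yates, F. (1937). \emph{The Design and Analysis of Factorial Experiments}. Imperial Bureau of Soil Science.

\end{thebibliography}

\newpage
\appendix

\section{Representation}
\label{app_rep}

\begin{pf}[Proof of Lemma~\ref{lemma_covers}]
Entropies are invariant to scaling, so all $x_i$ may be taken to be unit vectors.
I use two facts.
First, $h(W,v)$ is uniformly continuous on the compact set of pairs of a unitary matrix and a unit vector.
Second, unitary matrices over $\Q(\ii)$ are dense in the unitary group, as one sees by applying the Cayley transform to skew-Hermitian matrices over $\Q(\ii)$.

For (i), choose a finite set $\calU$ of unitary matrices over $\Q(\ii)$ such that every unitary $W$ has a $W'\in\calU$ with $|h(W,v)-h(W',v)|\leq\epsilon/2$ for all $v$.
Let $\calB$ consist of the bases $(W',\dots,W')$ with $W'\in\calU$.
By \eqref{eq_moments}, the Haar average of $\sum_ih(W,x_i)$ equals $h_dm$ for every $x$.
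Some $W$ does at least as well as the average, so some member of $\calB$ has entropy at most $(h_d+\epsilon/2)m$.
If each $h(W',x_i)$ is known to within $\epsilon/4$, the member with the smallest approximate entropy has true entropy at most $(h_d+\epsilon)m$.

For (ii), write $R=R_\varphi$, $\tau=\tau_\varphi$ and $\epsilon'=\epsilon/5$.
I first cover blocks of a constant length $\ell$.
Fix unit vectors $v_1,\dots,v_\ell$ and draw $W_1,\dots,W_\ell$ independently from the Haar measure.
The resulting probability vectors $p_1,\dots,p_\ell$ are independent and uniform on the simplex.
Consider the event
$$
    \mathcal E=\Big\{\sum_{i=1}^\ell h(p_i)\leq(\tau+\epsilon')\ell
    \quad\text{and}\quad
    \prod_{i=1}^\ell\varphi(p_i)\leq e^{(R+\epsilon')\ell}\Big\} \; .
$$
Under the tilted law with density $\prod_i\varphi(p_i)$, the $p_i$ are i.i.d., and $h(p_i)$ and $\ln\varphi(p_i)$ are integrable with means $\tau$ and $R$.
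By the law of large numbers, $\mathcal E$ has tilted probability at least $1/2$ for all large $\ell$.
The density is at most $e^{(R+\epsilon')\ell}$ on $\mathcal E$, so under the original law
$$
    \Pr(\mathcal E)\geq\tfrac12\,e^{-(R+\epsilon')\ell} \; .
$$

Let $\calX$ be a finite set of unit vectors such that every unit $v$ has a $v'\in\calX$ with $|h(W,v)-h(W,v')|\leq\epsilon'$ for all $W$.
This set does not depend on $\ell$.
Draw
$$
    M=\big\lceil2e^{(R+\epsilon')\ell}(\ell\ln|\calX|+1)\big\rceil
$$
independent tuples $(W_1,\dots,W_\ell)$.
For a given element of $\calX^\ell$, the probability that $\mathcal E$ fails for all of them is at most $e^{-1}|\calX|^{-\ell}$.
By a union bound, some choice of $M$ tuples serves all of $\calX^\ell$.
Fix $\ell$ so large that also $M\leq e^{(R+2\epsilon')\ell}$, and replace each matrix by one over $\Q(\ii)$, changing each entropy by at most $\epsilon'$.
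For every block of $\ell$ unit vectors, one of the $M$ tuples now has total entropy at most $(\tau+3\epsilon')\ell$.

Split the $m$ positions into $\lfloor m/\ell\rfloor$ blocks and fewer than $\ell$ remaining positions.
Let $\calB$ consist of all product bases that use one of the $M$ tuples on each block and the identity matrix elsewhere.
Then $|\calB|\leq e^{(R+\epsilon)m}$, and $\calB$ is easily listed.
Given the entropies to within $\epsilon'/2$, choose the approximately best tuple separately for each block.
This loses at most $\epsilon'\ell$ per block, and the remaining positions contribute at most $\ell\ln d\leq\epsilon'm$ for large $m$.
The total entropy is at most $(\tau+5\epsilon')m=(\tau+\epsilon)m$.

In both cases, the finitely many matrices involved are independent of $m$ and $f$ and form part of the program.
\end{pf}

\section{Evaluation}
\label{app_eval}

\begin{pf}[Proof of Lemma~\ref{lemma_structure}]
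Choose $0<\delta\leq\min\{1,\epsilon/6\}$ such that $\theta=e^{\delta^2/(4d)}$ is rational.
For bounded $m$, direct evaluation suffices, so let $m$ be large.

\smallskip\noindent\emph{Small integers.}
Suppose first that all coefficients and arguments are integers of absolute value at most $P$, where $2\leq P\leq\poly(m)$.
Then $\|f\|\leq\sqrt n\,P$ and $\|x\|\leq\sqrt n\,P^m$.
Algorithm~\ref{algo_eval} carries out the proof of Proposition~\ref{prop_rep}, so
$$
    |\sigma-f(x)|\leq\theta^{-mL/2}\,d^mP^{m+1} \; .
$$
This is at most $1/4$ for a suitable $L=O(\log(dP))=O(\log m)$.
Computing $\sigma$ numerically to within $1/8$ and rounding then returns $f(x)$.

Each table $F_U$ is obtained from the coefficients of $f$ by applying a $d\times d$ matrix along each of the $m$ axes in turn \citep{Yates1937}.
This takes $O(mn)$ operations on elements of $\Q(\ii)$ with $O(m)$ bits.

A query is processed in exact arithmetic in $K=\Q(\zeta)$.
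This field contains $\ii$, and it equals $\Q[X]/(X^{J/2}+1)$ because $J$ is a power of two.
Represent its elements by an integer polynomial of degree below $J/2$ and an integer denominator.
In one round, a factor $y_i$ is multiplied by the matrix
$$
    U_i\,\operatorname{diag}\big((\theta\zeta^l)^{k_{i,0}},\dots,(\theta\zeta^l)^{k_{i,d-1}}\big)\,U_i^* \; ,
$$
and the first factor is also multiplied by $g_l$.
Across all possible $U_i$, $l$ and scores, these multipliers have a common denominator and numerators with $\poly(m)$ bits.
The sum of the absolute values of the coefficients is submultiplicative modulo $X^{J/2}+1$.
Hence, throughout the $L$ rounds, all vector entries, the numbers $c_a$ and the running sum $\sigma$ have $\poly(m)$ bits, and every field operation takes time $\poly(m)$.

The probabilities $p_{i,j}$ lie in $K$ as well, since $K$ is closed under complex conjugation.
They can be computed exactly and then approximated to $\poly(m)$ bits in polynomial time.
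This is enough to select $U$, because $\calB$ is effective.
It is also enough to find a rational number $t$ within $1/2$ of $\min\{\ln(1/p_{i,j})/\delta,\,T+1\}$, and then $k_{i,j}=\min\{\lceil t+1/2\rceil,\,T+1\}$ satisfies \eqref{eq_scores}.

The set $A$ is enumerated by depth-first search.
A prefix $(a_1,\dots,a_i)$ is retained only if its score plus $\sum_{i'>i}\min_jk_{i',j}$ is at most $T$.
Every retained prefix extends to a member of $A$, so the search takes time $(|A|+1)\poly(m)$.
Altogether, a query takes time
$$
    J^Le^{(\tau+5\delta)m}\poly(m)=m^{O(\log m)}e^{(\tau+5\delta)m} \; .
$$

\smallskip\noindent\emph{General integers.}
If $b>n$, direct evaluation takes time $\poly(b)$.
Suppose therefore that $b\leq n$.
Since $|f(x)|\leq n2^{b(m+1)}$, the value $f(x)$ is determined by its residues modulo the first $O(bm)$ primes, each of which has $O(\log(bm))$ bits.
For each of these primes, replace the coefficients and arguments by their least non-negative residues and evaluate the resulting form \emph{over the integers}.
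The result is congruent to $f(x)$ modulo that prime.
The primes and the reduced forms do not depend on $x$, so they can be fixed during preprocessing.
This reduces the problem to $O(bm)$ instances of bit length $O(\log(bm))=O(m)$.
Applying the same reduction to each of them yields $O(bm^3)$ instances of bit length $O(\log m)$, to which the first part applies.
Reduction and reconstruction take time $\poly(m,b)$ per coefficient or query.
Since $5\delta<\epsilon$, all factors $m^{O(\log m)}$ are absorbed in the stated query time.

\smallskip\noindent\emph{Finite fields.}
Let the field be given as $(\Z/r\Z)[Y]/(E)$, with $r$ prime and $E$ monic of degree $\nu$.
Lift all coefficients and arguments to polynomials in $\Z[Y]$ of degree below $\nu$ with coefficients in $\{0,\dots,r-1\}$.
The lifted value is a polynomial whose coefficients are non-negative and at most $n(\nu r)^{m+1}$.
Substitute for $Y$ the smallest power of two exceeding this bound.
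This gives an integer instance of bit length $\poly(m,b)$.
The coefficients of the lifted value can be read off from the binary expansion of its answer, and reducing them modulo $r$ and $E$ gives $f(x)$.
\end{pf}

\begin{pf}[Proof of Proposition~\ref{prop_multipoint}]
For $d=2$, the smaller entry $t$ of $p$ is uniform on $[0,1/2]$.
Differentiation confirms that
$$
    \int_0^t h(y,1-y)\,dy=\frac t2-\frac{t^2}2\ln t+\frac{(1-t)^2}2\ln(1-t) \; ,
$$
which gives the mean entropy $\bar h_j$ on any interval $I_j$ in closed form.
The table lists five intervals, their probabilities $\pi_j$ and chosen weights $\beta_j$.
Its last two columns are rounded upwards.

\begin{center}
\begin{tabular}{lcccr}
\toprule
$I_j$ & $\pi_j$ & $\beta_j$ & $\bar h_j$ & $\ln(\beta_j/\pi_j)$\\
\midrule
$[0,\,0.02)$    & $0.04$ & $0.17$ & $0.0541$ & $1.4470$\\
$[0.02,\,0.06)$ & $0.08$ & $0.22$ & $0.1662$ & $1.0117$\\
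$[0.06,\,0.12)$ & $0.12$ & $0.19$ & $0.3007$ & $0.4596$\\
$[0.12,\,0.25)$ & $0.26$ & $0.22$ & $0.4742$ & $-0.1670$\\
$[0.25,\,0.5]$  & $0.50$ & $0.20$ & $0.6504$ & $-0.9162$\\
\bottomrule
\end{tabular}
\end{center}

\noindent
Let $\varphi=\beta_j/\pi_j$ when $t\in I_j$.
The weights sum to one, so $\varphi$ is a density, and
$$
    \tau_\varphi=\sum_j\beta_j\bar h_j<0.3374 \; , \qquad
    R_\varphi=\sum_j\beta_j\ln(\beta_j/\pi_j)<0.3360 \; .
$$
Since $0.49\ln2>0.3396$, Proposition~\ref{prop_tradeoff} with $\epsilon=0.002$ gives preprocessing time $n^{1.49}\poly(b)$ and query time $n^{0.49}\poly(b)$.
\end{pf}

\section{Optimality}
\label{app_opt}

\begin{pf}[Proof of Lemma~\ref{lemma_moments}]
For $m=1$, unitary invariance and \eqref{eq_moments} give equality.
For $m>1$, write $w=\sum_{j\in[d]}w_j\otimes e_j$, with $e_j$ the standard basis of $\C^d$, and let $x'=x_1\otimes\dots\otimes x_{m-1}$.
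Conditioning on $x'$ and applying the case $m=1$ to $x_m$ gives
$$
    \E\,|\langle w,x'\otimes x_m\rangle|^{2k}
    =\mu(k)\;\E\Big(\sum_{j}|\langle w_j,x'\rangle|^2\Big)^k \; .
$$
By Minkowski's inequality in $L^k$ and the induction hypothesis, the last expectation is at most
$$
    \Big(\sum_j\big(\E\,|\langle w_j,x'\rangle|^{2k}\big)^{1/k}\Big)^k
    \leq\mu(k)^{m-1}\Big(\sum_j\|w_j\|^2\Big)^k \; .
$$
The claim follows because $\sum_j\|w_j\|^2=\|w\|^2$.
\end{pf}

\begin{pf}[Proof of Proposition~\ref{prop_lower}]
For (i), let $x$ be a unit product vector, let $\gamma$ satisfy \eqref{eq_scheme}, and let $I$ be the support of $\gamma$.
The inner product of $x$ with $\sum_s\gamma_sw_s$ has modulus at least $1/2$.
The inequalities of Cauchy--Schwarz and H\"older therefore give
$$
    \frac1{4C^2}\leq\sum_{s\in I}|\langle w_s,x\rangle|^2
    \leq Q^{1-1/k}\Big(\sum_{s=1}^S|\langle w_s,x\rangle|^{2k}\Big)^{1/k} \; .
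$$
Raise both sides to the power $k$ and average over $x$.
Lemma~\ref{lemma_moments} yields $(2C)^{-2k}\leq Q^{k-1}S\,\mu(k)^m$, as claimed.

For (ii), fix $k>1$, take logarithms in (i) and use $\mu(1)=1/d$:
$$
    \liminf_{m\to\infty}\frac{\ln Q}{m}\geq\frac{\ln\mu(1)-\ln\mu(k)}{k-1} \; .
$$
As $k\downarrow1$, the right-hand side tends to $-\mu'(1)/\mu(1)=h_d=\alpha_d\ln d$ by \eqref{eq_moments} and \eqref{eq_alpha}.

For (iii), set $\delta=\min\{1,(\epsilon\ln d)/7\}$.
Let $\calB$ be the $(h_d+\delta)$-cover of Lemma~\ref{lemma_covers}(i), and let the $w_s$ be the $|\calB|\,n=O(n)$ vectors $u_a^U$.
Apply Proposition~\ref{prop_rep} with $L=\lceil2\sqrt m/\ln\theta\rceil$.
The error is at most $\exp(-m^{3/2})$, and $\|\gamma\|\leq2$.
Since $J^L=\exp(O(\sqrt m\log m))$, the number of probes is at most $J^Le^{(h_d+6\delta)m}\leq n^{\alpha_d+\epsilon}$ for all large $m$.
\end{pf}

\end{document}
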